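\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pv}{\partial_v}
\newcommand{\Bw}{B^{\rm w}}
\newcommand{\Bt}{B^{\rm t}}
\newcommand{\Bs}{B^{\rm s}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{center}
{\Large\bf Hardy-type Criteria for the Kramers Equation\\[2pt]
and the Helffer--Nier Conjecture}

\medskip Claude. Autonomous unpublished manuscript
\end{center}

{\renewcommand{\thefootnote}{}\footnotetext{{\it Key words and phrases}.
Kramers--Fokker--Planck operator, hypocoercivity, Hardy-type inequality, splitting technique, compact resolvent, Witten Laplacian.}}

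\begin{abstract}
We study the Kramers--Fokker--Planck operator on the line, for an arbitrary smooth potential with finite Gibbs measure. Its $L^2$ relaxation time is determined, up to universal factors and for every friction, by two explicit isoperimetric constants. We also give a necessary and sufficient condition for its resolvent to be compact. No bound on the derivatives of the potential is assumed. It follows that the conjecture of Helffer and Nier, which relates this compactness to that of the resolvent of the Witten Laplacian, is false. The conjecture fails as well for a polynomial in two variables.
\end{abstract}

For a reversible diffusion on the line, Hardy-type inequalities decide whether there is a spectral gap and whether the spectrum is discrete \cite{KK,Mu,C05}. Chen \cite{C13} obtains such inequalities in a two-sided form. He splits the interval at a point, uses a one-sided inequality on each half, and removes the point from the answer by a harmonic sum of the two tail masses. Here we carry this method to the Kramers equation, whose generator is neither symmetric nor elliptic. To our knowledge, no necessary and sufficient condition on a general potential was available there for either question. For the second one, Helffer and Nier \cite[Conjecture 1.2]{HN} proposed that the Kramers--Fokker--Planck operator has compact resolvent exactly when the Witten Laplacian with the same potential has.

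We answer both questions in dimension one. The first section splits phase space along energy levels and along intervals of equal action. This reduces the rate of convergence to two Hardy-type inequalities, one on a line and one on a tree (Theorem \ref{main1}). The second section gives the criterion for compactness (Theorem \ref{main2}). The third section disproves the conjecture, and shows that the Poincar\'e inequality does not imply exponential convergence.

\section{Exponential convergence.}

Let $V\in C^\infty(\R)$ and suppose that $\mu(dx)=e^{-V}dx$ is a finite measure. Let ${\rm g}$ be the standard Gaussian law and $m=\mu\otimes{\rm g}$. Norms and inner products are those of $L^2(m)$, and $\Var(f)=\inf_c\|f-c\|^2$. For a friction $\gamma>0$, put
$$H=\frac{v^2}2+V(x),\quad T=v\partial_x-V'(x)\pv,\quad \pv^*=v-\pv,\quad K=T+\gamma\pv^*\pv .$$
Note that $T$ is antisymmetric and $TH=0$. We write $K$ also for the closure from $C_c^\infty(\R^2)$, which is maximal accretive for every smooth $V$ \cite[\S5.2]{HN}. It satisfies ${\rm Re}\langle Kf,f\rangle=\gamma\|\pv f\|^2$. Since $K^*1=0$ and $e^{-tK}$ is a contraction, $K1=0$. The quantity to be estimated is the relaxation time
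$$\tau_\gamma=\inf\{t>0:\ \|e^{-tK}f\|\le e^{-1}\|f\|\text{ for all }f\perp1\}.$$
It is finite iff $e^{-tK}$ converges exponentially in operator norm. The signs $\lesssim$ and $\asymp$ involve universal constants only.

For a bounded interval $J$, define its height and its {\it action} by
$$M_J=\sup_JV,\qquad a(J)=\int_J\sqrt{1+M_J-V}\,dx .$$
Our two constants come from two ways of cutting the line.

A {\it well} of level $E$ is a connected component $I$ of $\{V<E\}$. It is bounded because $\mu$ is finite, and $V=E=M_I$ at both of its ends. Let $\mathscr W$ be the set of wells of integer level. For $I\in\mathscr W$, put $c(I)=e^{-M_I}a(I)$. Put $S_I=I$ if $\mu(I)\le\mu(\R)/2$, and $S_I=\R\setminus I$ otherwise. Define
\begin{equation}\label{Bw}
\Bw=\sup_{I\in\mathscr W}\ \frac1{\mu(S_I)}\sum_{I'\in\mathscr W:\ S_{I'}\subset S_I}\frac{\mu(S_{I'})^2}{c(I')} .
\end{equation}

Next, starting from $x_0=0$, cut the line into {\it cells} $J_k=[x_k,x_{k+1}]$, $k\in\Z$, with $a(J_k)=1/\gamma$. This determines the $x_k$, since $a$ is continuous and strictly increasing in each direction. The cells have length at most $1/\gamma$ and cover $\R$. Write $M_k=M_{J_k}$ and choose $b_k\in J_k$ with $V(b_k)=M_k$. With the harmonic sum of \cite{C13}, define
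\begin{equation}\label{Bg}
\rho(x,y)=\big[\mu(-\infty,x)^{-1}+\mu(y,\infty)^{-1}\big]^{-1},\qquad
B_\gamma=\sup_{j\le k}\ \rho(b_j,b_k)\sum_{i=j}^ke^{M_i}.
\end{equation}
If a function equals $0$ on $(-\infty,x)$ and $R$ on $(y,\infty)$, its variance is at least $R^2\rho(x,y)$.

We shall prove that $\tau_\gamma\asymp\gamma^{-1}(1+\Bw)+B_\gamma$. There are four steps: a comparison of $\tau_\gamma$ with a Poincar\'e-type inequality, two Hardy-type inequalities, the upper estimate, and the lower estimate. Until Theorem \ref{main1} we take $\gamma=1$ and write $\tau=\tau_1$.

Let $\|f\|_+^2=\|f\|^2+\|\pv f\|^2$, and let $\|\cdot\|_-$ be the dual norm. From $T=K-\pv^*\pv$ we get
\begin{equation}\label{Tf}
\|Tf\|_-\le\|Kf\|+\|\pv f\|.
\end{equation}
Denote by $A$ the optimal constant in the following inequality, of the type introduced in \cite{AAMN}:
$$\Var(f)\le A\,D(f),\qquad D(f)=\|\pv f\|^2+\|Tf\|_-^2,\qquad f\in\mathscr C:=C_c^\infty(\R^2)+\mathbb C .$$

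\begin{lemma}\label{upper}
We have $\tau\lesssim1+A$.
\end{lemma}

\begin{proof}
Let $f\in\mathscr C$, $f\perp1$, $\|f\|=1$ and $\omega\in\R$. Suppose that $\varepsilon=\|(K-i\omega)f\|\le1/4$. Then $\|\pv f\|^2\le\varepsilon$. Put $\check f(x,v)=f(x,-v)$. By the Gaussian Poincar\'e inequality, the odd part of $f$ in $v$ has squared norm at most $\varepsilon$. Hence $\langle f,\check f\rangle\ge1-2\varepsilon\ge1/2$.

Reversing the velocity turns $T$ into $-T$, so $\langle Kf,\check f\rangle$ is real (this symmetry is also used in \cite{HHS}). Taking the imaginary part of $\langle(K-i\omega)f,\check f\rangle$ gives $|\omega|\le2\varepsilon$. Thus $\|Kf\|\le3\varepsilon$, and (\ref{Tf}) gives $D(f)\le8\varepsilon$. So $1\le8A\varepsilon$.

As $\mathscr C$ is a core, $\|(K-i\omega)f\|\ge\Psi\|f\|$ for all real $\omega$ and all $f\perp1$ in the domain, where $\Psi=\min\{1/4,1/(8A)\}$. For a maximal accretive operator, such a bound implies $\|e^{-tK}\|\le e^{\pi/2-\Psi t}$ by Wei's theorem \cite{Wei}. Apply this on the orthogonal complement of the constants.
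\end{proof}

For lower bounds we use test functions. Call $f$ {\it admissible} if it is locally Lipschitz, $f,\pv f\in L^2(m)$, and $Tf=\pv^*G$ in the sense of distributions for some $G\in L^2(m)$. Then put $\ell(f)=\|\pv f\|+\|G\|$.

\begin{lemma}\label{test}
If $f$ is admissible, then for all $u\in L^2(m)$ and $t>0$,
\begin{equation}\label{slow}
|\langle u-e^{-tK}u,f\rangle|\le\ell(f)\sqrt{t/2}\,\|u\|.
\end{equation}
Moreover $\tau\ge1/7$, and $\Var(f)\le2\tau\,\ell(f)^2$ when $\tau<\infty$.
\end{lemma}

\begin{proof}
We have $\langle Ku,f\rangle=\langle\pv u,\pv f-G\rangle$ for $u\in C_c^\infty$, hence on the domain of $K$. Also $\int_0^t\|\pv e^{-sK}u\|^2ds\le\|u\|^2/2$. Integration in time and density give (\ref{slow}). Take for $u$ the function $f$ minus its mean, and let $t\downarrow\tau$. Then $(1-e^{-1})\|u\|\le\ell(f)\sqrt{\tau/2}$, which is the bound on the variance. Finally, $f=e^{iH}$ is admissible with $G=0$ and $\ell(f)^2=\mu(\R)$. Since $|\int e^{iv^2/2}d{\rm g}|^2=2^{-1/2}$, its variance is at least $(1-2^{-1/2})\mu(\R)$. So $\tau\ge1/7$.
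\end{proof}

We turn to the two Hardy-type inequalities. Each is proved by splitting at a median. Let $U_k=(b_{k-1},b_k)$, which may be empty. For $I\in\mathscr W$, let $I^+$ be the well of level $M_I+1$ containing $I$. Put $n(x)=\lfloor V(x)\rfloor+1$, and let $I(x)$ be the well of level $n(x)$ containing $x$.

\begin{lemma}\label{hardy}
{\rm(1)} If $g$ equals a constant $g_k$ on each $U_k$, then
$$\Var(g)\le8B_1\sum_ke^{-M_k}|g_{k+1}-g_k|^2.$$
{\rm(2)} For every real function $h$ on $\mathscr W$,
$$\Var\big(h(I(\cdot))\big)\le4\Bw\sum_{I\in\mathscr W}c(I)\,|h(I)-h(I^+)|^2.$$
\end{lemma}

\begin{proof}
(1) Choose $l$ with $\mu(-\infty,b_{l-1})\le\mu(\R)/2\le\mu(-\infty,b_l)$. For $k\ge l$ we have $\rho(b_l,b_k)\ge\mu(b_k,\infty)/2$, so that
$$\mu(b_k,\infty)\sum_{i=l}^ke^{M_i}\le2B_1.$$
The discrete one-sided Hardy inequality \cite{Mu,C05} holds with four times the supremum of the left-hand side. Therefore
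$$\int_{b_l}^\infty|g-g_l|^2d\mu\le8B_1\sum_{k\ge l}e^{-M_k}|g_{k+1}-g_k|^2.$$
Add the symmetric estimate on $(-\infty,b_{l-1})$.

(2) Two wells are nested or disjoint. The wells with $\mu(I)>\mu(\R)/2$ form a chain, which has a least element because $\mu\{V<n\}\to0$ as $n\to-\infty$. It follows that two sets $S_I$ are nested or disjoint, and that each point lies in finitely many of them. Put $d_I=h(I)-h(I^+)$. Then
$$h(I(x))-h(I(y))=\sum_Id_I\big(1_I(x)-1_I(y)\big),$$
so $h(I(\cdot))$ differs by a constant from $\sum_I\pm d_I1_{S_I}$.

The dyadic Carleson embedding theorem (see \cite{NTV}, and \cite{ARS} for trees) applies to any countable family of nested or disjoint sets. It states that $\sum_{S'\subset S}w_{S'}\le B\mu(S)$ for all $S$ implies
$$\sum_Sw_S\Big(\frac1{\mu(S)}\int_S\varphi\,d\mu\Big)^2\le4B\int\varphi^2d\mu.$$
By (\ref{Bw}), we obtain $\sum_Ic(I)^{-1}(\int_{S_I}\varphi\,d\mu)^2\le4\Bw\int\varphi^2d\mu$. The assertion is the dual of this inequality.
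\end{proof}

To bring these inequalities to bear on $D(f)$, we split phase space along energy levels. Fix a probability density $\chi\in C_c^\infty(1,2)$. For $n\in\Z$ and $x\in O_n:=\{V<n\}$, put
$$p_n(x)=\sqrt{1+n-V(x)},\qquad f_n(x)=\frac12\int_\R f(x,v)\,\chi(H-n)\,|v|\,dv .$$
Thus $f_n(x)$ is an average of $f(x,\cdot)$ over the energies between $n+1$ and $n+2$. For $J\subset\R$, put
$$a_n(J)=\int_{J\cap O_n}p_n\,dx,\qquad D_n(J)=e^{-n}\int_{J\cap O_n}\Big(\frac{|f_n'|^2}{p_n}+p_n|f_{n+1}-f_n|^2\Big)dx .$$
By the Schwarz inequality,
\begin{equation}\label{osc}
e^{-n}(\osc_Jf_n)^2\le a_n(J)\,D_n(J)\qquad\text{for every interval }J\subset O_n.
\end{equation}

\begin{lemma}\label{levels}
Let $f\in\mathscr C$ be real and $F(x)=f_{n(x)}(x)$. Then
$$\sum_nD_n(\R)+\|f-F\|^2\lesssim D(f).$$
\end{lemma}

\begin{proof}
Let $x\in O_n$. The set of $v$ with $n+1<H<n+3$ has length $\lesssim1/p_n$, and $|v|\asymp p_n$ on it. Hence
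$$p_n|f_{n+1}-f_n|^2\le p_n\Big(\int_{n+1<H<n+3}|\pv f|\,dv\Big)^2\lesssim\int_{n+1<H<n+3}|\pv f|^2dv .$$
After multiplication by $e^{-n}$, integration and summation, these terms are $\lesssim\|\pv f\|^2$.

Next, the derivative in $x$ at fixed energy is $v^{-1}T$. So
$$f_n'(x)=\frac12\int Tf\,\sgn(v)\,\chi(H-n)\,dv .$$
Take finitely many bounded functions $\alpha_n$ with compact support in $O_n$, and set
$$\Phi=\sgn(v)\sum_n\alpha_n(x)\,e^{H-n}\chi(H-n).$$
The terms have disjoint supports and vanish near $v=0$. Therefore
$$\sum_ne^{-n}\!\int\alpha_nf_n'\,dx=\sqrt{\pi/2}\,\langle Tf,\Phi\rangle,\qquad
\|\Phi\|_+^2\lesssim\sum_ne^{-n}\!\int\alpha_n^2p_n\,dx .$$
By duality, $\sum_ne^{-n}\int_{O_n}|f_n'|^2p_n^{-1}dx\lesssim\|Tf\|_-^2$.

Finally, $F(x)$ is the mean of $f(x,\cdot)$ under a probability law whose density with respect to ${\rm g}$ is universally bounded. The Gaussian Poincar\'e inequality gives $\|f-F\|\lesssim\|\pv f\|$.
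\end{proof}

The next proposition is the main step. It writes $F$ as a step function, plus a function of the wells, plus a small remainder. We shall use the elementary inequality
\begin{equation}\label{young}
\sum_ne^{-n}\Big(\sum_{j\le n}|d_j|\Big)^2\lesssim\sum_je^{-j}d_j^2,
\end{equation}
which is Young's inequality for the sequence $e^{-j/2}|d_j|$.

\begin{proposition}\label{split}
We have $A\lesssim1+\Bw+B_1$.
\end{proposition}

\begin{proof}
It is enough to consider a real $f\in\mathscr C$.

(a) {\it The step function.} Put
$$n_k=\lfloor\min\{M_{k-1},M_k\}\rfloor+1,\qquad g_k=f_{n_k}(x_k),\qquad \hat J_k=J_{k-1}\cup J_k,$$
and let $g=g_k$ on $U_k$. Let $n\ge n_k$. The lower of the cells $J_{k-1},J_k$ lies in $O_n$, and its $a_n$-measure is at least $1$. So it contains an interval $Q\ni x_k$ with $a_n(Q)=1$, and then $a_{n+1}(Q)\le\sqrt2$. We have
$$|f_{n+1}(x_k)-f_n(x_k)|\le\int_Q|f_{n+1}-f_n|\,p_n\,dx+\osc_Qf_n+\osc_Qf_{n+1}.$$
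By (\ref{osc}), the square of this is $\lesssim e^n[D_n(\hat J_k)+D_{n+1}(\hat J_k)]$. Now (\ref{young}) gives
$$\sum_{n\ge n_k}e^{-n}|f_n(x_k)-g_k|^2\lesssim\sum_nD_n(\hat J_k).$$

For $n\ge n_k$, take the well of level $n$ containing $x_k$, and intersect it with the union of those cells $J_i$, $i\in\{k-1,k\}$, for which $M_i\ge n-1$. Call the result $Z_{k,n}$. It is empty or an interval containing $x_k$. On such a cell $p_n^2\le2(1+M_i-V)$, so $a_n(Z_{k,n})\le3$. The last display, (\ref{osc}) and Lemma \ref{levels} yield
\begin{equation}\label{key}
\sum_k\sum_{n\ge n_k}e^{-n}\sup_{Z_{k,n}}|f_n-g_k|^2\lesssim D(f).
\end{equation}
For $n=\lfloor M_k\rfloor+1$, the cell $J_k$ lies in both $Z_{k,n}$ and $Z_{k+1,n}$. Consequently
\begin{equation}\label{genergy}
\sum_ke^{-M_k}|g_{k+1}-g_k|^2\lesssim D(f).
\end{equation}

(b) {\it Two kinds of wells.} Call $I\in\mathscr W$ {\it outer} if it contains some $b_i$, and {\it inner} otherwise. We need two facts.

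First, an inner well $I$ lies in one $U_k\subset\hat J_k$. If it meets $J_k$, its right end lies in $J_k$, so $M_k\ge M_I$. The same holds for $J_{k-1}$ and the left end. Thus $I$ is covered by those of $J_{k-1},J_k$ whose height is at least $M_I$. In particular $|I|\le a(I)\le2$.

Second, let an outer well of level $n$ contain a point $x\in U_k$. Then it contains $b_{k-1}$ or $b_k$, hence the whole corresponding cell, hence $x_k$. Also $n\ge n_k$. If moreover $x\in J_i$ with $i\in\{k-1,k\}$ and $M_i\ge n-1$, then $x\in Z_{k,n}$.

(c) {\it The function of the wells.} For an inner well $I\subset U_k$ of level $n$, let $\langle\cdot\rangle_I$ denote the mean over $I$ with weight $p_n$, and put $h(I)=\langle f_n\rangle_I-g_k$. Put $h=0$ on outer wells. We claim that
\begin{equation}\label{henergy}
\sum_Ic(I)\,|h(I)-h(I^+)|^2\lesssim D(f).
\end{equation}
Only inner wells $I$ contribute. For these, $c(I)\langle f_{n+1}-f_n\rangle_I^2\le D_n(I)$. It therefore remains to bound the sum of the terms
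$$t(I)=c(I)\,\big|\langle f_{n+1}\rangle_I-g_k-h(I^+)\big|^2.$$

If $I^+$ is inner, then $t(I)\le e^{-n}a(I)(\osc_{I^+}f_{n+1})^2$. The actions of all wells $I$ with the same $I^+$ add up to at most $a(I^+)\le2$. By (\ref{osc}), their total contribution is $\lesssim D_{n+1}(I^+)$.

If $I^+$ is outer, then $I\subset Z_{k,n+1}$ by the two facts in (b). So
$$t(I)\le e^{-n}a(I)\sup_{Z_{k,n+1}}|f_{n+1}-g_k|^2.$$
For fixed $k$ and $n$, the actions of these wells add up to at most $a_{n+1}(Z_{k,n+1})\le3$. Now (\ref{henergy}) follows from (\ref{key}) and Lemma \ref{levels}.

(d) {\it The remainder.} Put $r=F-g-h(I(\cdot))$. Let $x\in U_k$ and $n=n(x)$, so that $V(x)\ge n-1$.

If $I=I(x)$ is inner, then $|r(x)|\le\osc_If_n$. The points with $I(x)=I$ have $\mu$-measure at most $2e^{1-n}$, so they contribute $\lesssim D_n(I)$ to $\|r\|^2$.

If $I(x)$ is outer, then $x\in Z_{k,n}$ by (b), and $r(x)=f_n(x)-g_k$. For fixed $k$ and $n$, such points have $\mu$-measure at most $3e^{1-n}$.

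Hence $\|r\|^2\lesssim D(f)$, again by (\ref{key}) and Lemma \ref{levels}. Since
$$f=(f-F)+r+g+h(I(\cdot)),$$
the proposition follows from Lemmas \ref{hardy} and \ref{levels}, (\ref{genergy}) and (\ref{henergy}).
\end{proof}

For the lower estimate, indicator functions of wells and of half-lines must be replaced by admissible functions. Let $\zeta(s)=\min\{\max\{-s,0\},1\}$.

\begin{lemma}\label{step}
Let $J$ be a compact interval, $b\in J$ and $M=V(b)$. Suppose that $\int_J\sqrt{1+(M-V)_+}\,dx=1$. Then there is an admissible $\phi$ such that $\phi-1_{\{x>b\}}$, $\pv\phi$ and $G$ vanish for $x\notin J$, and
$$\ell(\phi)^2+\|\phi-1_{\{x>b\}}\|^2\lesssim e^{-M}.$$
\end{lemma}

\begin{proof}
Let $s(x)=\int_{-\infty}^x1_J\sqrt{1+(M-V)_+}$, which increases from $0$ to $1$. Define
$$\phi=\zeta(H-M)\,1_{\{x>b\}}+\big(1-\zeta(H-M)\big)s(x).$$
This is locally Lipschitz, because $\zeta(H-M)=0$ at $x=b$. We have $T\phi=(1-\zeta(H-M))\,v\,s'=\pv^*G$, where
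$$G=s'(x)\,\Gamma(H),\qquad\Gamma(E)=\int_E^\infty\big(1-\zeta(E'-M)\big)e^{E-E'}dE'\le\min\{1,e^{E-M+1}\}.$$
Thus $\Gamma(H)^2e^{-H}\le e^{2-M}e^{-|H-M|}$. Since
$$\int e^{-|H-M|}dv\lesssim\big(1+(M-V)_+\big)^{-1/2},$$
we get $\|G\|^2\lesssim e^{-M}\int_Js'\,dx=e^{-M}$. The same integral bounds $\|\phi-1_{\{x>b\}}\|^2$, as this difference is at most $1_J1_{\{H>M-1\}}$ in modulus and $|J|\le1$. Finally $|\pv\phi|\le|v|\,1_J1_{\{M-1<H<M\}}$, whence
$$\|\pv\phi\|^2\lesssim e^{-M}\int_J\sqrt{(M-V)_+}\,dx\le e^{-M}.\qedhere$$
\end{proof}

\begin{proposition}\label{lower}
We have $1+\Bw+B_1\lesssim\tau$.
\end{proposition}

\begin{proof}
We may assume $\tau<\infty$. By Lemma \ref{test}, for admissible $f$ and any $g$,
\begin{equation}\label{approx}
\Var(g)\lesssim\tau\big(\ell(f)^2+\|f-g\|^2\big).
\end{equation}

(a) Let $\phi_i$ be given by Lemma \ref{step} for $J_i$ and $b_i$. For $j\le k$, put
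$$f=\sum_{i=j}^ke^{M_i}\phi_i,\qquad g=\sum_{i=j}^ke^{M_i}1_{\{x>b_i\}},\qquad R=\sum_{i=j}^ke^{M_i}.$$
The cells have disjoint interiors, so $\ell(f)^2+\|f-g\|^2\lesssim R$. As $\Var(g)\ge R^2\rho(b_j,b_k)$, we get $B_1\lesssim\tau$.

(b) For finitely many real numbers $d_I$, put
$$f=\sum_Id_I1_I(x)\,\zeta(H-M_I),\qquad g=\sum_Id_I1_I(x).$$
Then $f$ is Lipschitz and $Tf=0$. The $v$-derivatives of the terms live on the disjoint sets $\{x\in I,\ M_I-1<H<M_I\}$. Therefore $\ell(f)^2\lesssim\sum c(I)d_I^2$.

For fixed $x$, the set of $v$ with $n-1\le H<n$ has length at most $3$. On it, $|f-g|\le\sum_{I\ni x,\ M_I\le n}|d_I|$. So (\ref{young}) gives
$$\|f-g\|^2\lesssim\sum e^{-M_I}|I|\,d_I^2\le\sum c(I)d_I^2.$$
Since $1_{S_I}$ is $1_I$ or $1-1_I$, it follows from (\ref{approx}) that
$$\Var\Big(\sum d_I1_{S_I}\Big)\lesssim\tau\sum c(I)d_I^2.$$

Now fix $I_0$, and take $d_I=\mu(S_I)/c(I)$ for finitely many $I$ with $S_I\subset S_{I_0}$. Let $\Sigma=\sum\mu(S_I)^2/c(I)=\sum c(I)d_I^2$. The function $\sum d_I1_{S_I}$ has integral $\Sigma$. It vanishes off $S_{I_0}$, a set of at most half the total mass. So its variance is at least $\Sigma^2/(2\mu(S_{I_0}))$. Hence $\Sigma\lesssim\tau\mu(S_{I_0})$, that is, $\Bw\lesssim\tau$.
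\end{proof}

\begin{theorem}\label{main1}
There is a universal constant $C$ such that, for every $V\in C^\infty(\R)$ with $\int e^{-V}dx<\infty$ and every $\gamma>0$,
$$\frac1C\Big(\frac{1+\Bw}\gamma+B_\gamma\Big)\le\tau_\gamma\le C\Big(\frac{1+\Bw}\gamma+B_\gamma\Big),$$
where $\Bw$ and $B_\gamma$ are given by (\ref{Bw}) and (\ref{Bg}). In particular, the Kramers equation converges exponentially in $L^2(m)$ iff $\Bw+B_\gamma<\infty$.
\end{theorem}

\begin{proof}
For $\gamma=1$, combine Lemma \ref{upper} with Propositions \ref{split} and \ref{lower}. In general, the substitution $y=\gamma x$ turns $K$ into $\gamma$ times the operator with friction $1$ and potential $V(y/\gamma)$. For that potential the two constants are $\Bw$ and $\gamma B_\gamma$.
\end{proof}

The cells can be dispensed with when $V$ does not oscillate much. Put
$$\Bt=\sup_x\rho(x,x)\,e^{V(x)},\qquad\Bs=\sup_{x<y}\rho(x,y)\int_x^ye^{V}.$$
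The constant $\Bs$ is the one which, by \cite{C13}, estimates the Poincar\'e constant of $\m\mu$ within a factor $4$.

\begin{corollary}\label{three}
For every $V$ as above,
$$\tau_\gamma\gtrsim\frac{1+\Bw}\gamma+\Bt+\gamma\Bs .$$
If $\R$ is a union of $N$ intervals on each of which $V$ is monotone, the reverse inequality holds with an additional factor $N$.
\end{corollary}

\begin{proof}
For the lower bound we may take $\gamma=1$, by the same substitution. Lemma \ref{step} with arbitrary $b$, together with (\ref{approx}), gives $\Bt\lesssim\tau$. The function $f(z)=\int_{-\infty}^z1_{(x,y)}e^V$ is admissible with $G=f'$, so Lemma \ref{test} gives $\Bs\le2\tau$.

For the upper bound, fix $j\le k$ and let $M=\max_{[b_j,b_k]}V$. The cells $J_j$ and $J_k$, and those on which $V$ is not monotone, contribute at most $(N+1)e^M$ to $\sum_{i=j}^ke^{M_i}$. The remaining cells lie in $[b_j,b_k]$. If $\osc_{J_i}V\le1$, then $|J_i|\ge1/(\sqrt2\gamma)$, so $e^{M_i}\lesssim\gamma\int_{J_i}e^V$. Cells with $\osc_{J_i}V>1$ in one interval of monotonicity have heights more than $1$ apart, so they contribute at most $2e^M$. Hence $B_\gamma\lesssim N\Bt+\gamma\Bs$.
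\end{proof}

Earlier results on exponential convergence give sufficient conditions. Those of \cite{HeN,Vi,DMS,AAMN,CLW,BS} combine a Poincar\'e inequality for $\mu$ with a restriction on the derivatives of $V$, such as $|V''|\le C(1+|V'|)$. They hold in every dimension. For convex potentials the rates in \cite{CLW} have the optimal order; see also \cite{EL}, where relaxation times are bounded from below. Low-temperature asymptotics for a fixed landscape and friction are proved in \cite{HHS}. The tree of wells appears in \cite{FW} as the state space of the limit of small friction. Theorem \ref{main1} is confined to the line, but it is two-sided, and uniform in both the potential and the friction.

The three terms of Corollary \ref{three} correspond to the three regimes of Kramers \cite{Kr}: diffusion in energy, passage over a barrier, and diffusion in space. The turnover between them is treated formally in \cite{MM}. Here it is obtained up to universal factors.

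\begin{example}
Let $V=\beta(x^2-1)^2$. Uniformly in $\beta\ge1$ and $\gamma>0$,
$$\tau_\gamma\asymp\frac{e^\beta}\beta\Big(\frac1\gamma+\sqrt\beta+\gamma\Big).$$
\end{example}

\begin{proof}
We have $\mu(\R)\asymp\beta^{-1/2}$ and $\int_{-\sqrt2}^{\sqrt2}e^V\asymp\int_{-1}^1e^V\asymp e^\beta\beta^{-1/2}$. For $x\ge\sqrt2$, convexity gives $e^{V(x)}\mu(x,\infty)\le1/V'(x)\lesssim1/\beta$. It follows that $\Bt\asymp e^\beta\beta^{-1/2}$ and $\Bs\asymp e^\beta/\beta$.

For $1\le n\le\beta$ there are two wells of level $n$. Each has $S_I=I$, $\mu(I)\asymp\beta^{-1/2}$ and $a(I)\asymp n\beta^{-1/2}$. Their contribution to (\ref{Bw}) is $\asymp\sum_{1\le n\le\beta}e^n/n\asymp e^\beta/\beta$. For $n>\beta$ there is one well, with $S_I=\R\setminus I$ and $\mu(S_I)\lesssim c(I)$. By convexity, $\mu(S_{I^+})\le e^{-1}\mu(S_I)$. So these wells contribute $\lesssim1$. Apply Corollary \ref{three}.
\end{proof}

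\section{Compactness of the resolvent.}

The assumptions on $V$ are unchanged. We show that compactness is governed by the following two conditions. The first concerns the tails:
\begin{equation}\label{C1}
\lim_{x\to\infty}e^{V(x)}\mu(x,\infty)=0=\lim_{x\to-\infty}e^{V(x)}\mu(-\infty,x).
\end{equation}
The second says that the mean depth of distant wells tends to zero:
\begin{equation}\label{C2}
\frac1{|I|}\int_I(M_I-V)\,dx\longrightarrow0\qquad\text{as }{\rm dist}(0,I)\to\infty.
\end{equation}
Here $I$ runs over the wells of all real levels, and (\ref{C2}) is void if there are no distant wells. Both conditions are invariant under dilations of $x$, so we again take $\gamma=1$.

\begin{proposition}\label{nec}
If $K$ has compact resolvent, then (\ref{C1}) and (\ref{C2}) hold.
\end{proposition}

\begin{proof}
The Laplace transform of (\ref{slow}) gives, for admissible $f$ with $\|f\|=1$ and for $\lambda>0$,
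$$|1-\langle\lambda(\lambda+K)^{-1}f,f\rangle|\le\ell(f)\,\lambda^{-1/2}.$$
If the resolvent is compact, the inner product tends to $0$ along every weakly null sequence. As $\lambda$ is arbitrary, $\ell(f)/\|f\|$ cannot stay bounded along admissible functions whose supports go to infinity.

Suppose that $e^{V(b)}\mu(b,\infty)\ge\varepsilon$ for arbitrarily large $b$. Apply Lemma \ref{step} to an interval $J$ with right end $b$. Then $\phi$ vanishes for $x<b-1$, and
$$\ell(\phi)^2\lesssim e^{-V(b)}\le\varepsilon^{-1}\mu(b,\infty)\le\varepsilon^{-1}\|\phi\|^2.$$
This is excluded. The left tail is symmetric, so (\ref{C1}) holds.

Suppose next that arbitrarily distant wells $I$ have mean depth at least $\varepsilon$. Let $u=M_I-V$ and $I_\varepsilon=\{x\in I:u>\varepsilon/2\}$. The function $f=1_I(x)(M_I-H)_+$ is admissible with $G=0$. For some $c_\varepsilon>0$,
$$\ell(f)^2\le e^{-M_I}\int_Ie^u\,dx,\qquad\|f\|^2\ge c_\varepsilon e^{-M_I}\int_{I_\varepsilon}e^u\,dx .$$
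Since $\varepsilon|I|/2\le\int_{I_\varepsilon}u\le\int_{I_\varepsilon}e^u$, we have
$$\int_Ie^u\le\big(1+2e^{\varepsilon/2}/\varepsilon\big)\int_{I_\varepsilon}e^u.$$
So $\ell(f)/\|f\|$ is bounded, which is again excluded.
\end{proof}

For the converse, consider
$$\mathscr B=\{f\in C_c^\infty(\R^2):\ \|f\|+\|Kf\|\le1\}.$$
On $\mathscr B$ we have $\|\pv f\|\le1$ and $\|Tf\|_-\le2$. Integration by parts in $v$ gives $\|vf\|\le\|f\|+2\|\pv f\|\le3$. We split along energy levels once more, this time for $|f|^2$ and with a fine mesh. On $\Omega=\{(x,E):E>V(x)\}$, put $d\sigma=e^{-E}dx\,dE$ and
$$q(x,E)=\sum_\pm\big|f\big(x,\pm\sqrt{2(E-V(x))}\big)\big|^2,\qquad q_\delta(x,E)=\int q(x,E+s)\chi_\delta(s)\,ds .$$
Here $0<\delta\le1$, and $\chi_\delta\in C_c^\infty(0,\delta)$ is a fixed probability density.

\begin{lemma}\label{qlemma}
There are constants $C_\delta$ such that, for $f\in\mathscr B$,
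$$\int_\Omega\big(1+\sqrt{E-V}\big)q_\delta\,d\sigma\lesssim1,\qquad\int_\Omega|\partial_xq_\delta|\,d\sigma\le C_\delta,$$
$$\int_\Omega|q(x,E)-q_\delta(x,E+\delta)|\,d\sigma\lesssim\delta .$$
\end{lemma}

\begin{proof}
Since $dE=|v|\,dv$, we have
$$\int_\Omega\big(1+\sqrt{E-V}\big)q\,d\sigma\lesssim\int(|v|+v^2)|f|^2dm\lesssim1,\qquad
\int_\Omega|\partial_Eq|\,d\sigma\lesssim\int\big|\pv|f|^2\big|\,dm\lesssim1.$$
These give the first and third estimates. For the second, let $\alpha$ be a real measurable function on $\Omega$ with $|\alpha|\le1$. As in Lemma \ref{levels},
$$\int_\Omega\alpha\,\partial_xq_\delta\,d\sigma=\sqrt{2\pi}\int\Phi\,T|f|^2\,dm=2\sqrt{2\pi}\,{\rm Re}\langle Tf,\Phi f\rangle,$$
where
$$\Phi=\sgn(v)\int_{V(x)}^\infty\alpha(x,E)\,e^{H-E}\chi_\delta(H-E)\,dE.$$
This function vanishes near $v=0$. It satisfies $|\Phi|\le e$, and $|\pv\Phi|/|v|$ is bounded in terms of $\delta$. Hence so is $\|\Phi f\|_+$, and $\|Tf\|_-\le2$ finishes the proof.
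\end{proof}

\begin{proposition}\label{suf}
If (\ref{C1}) and (\ref{C2}) hold, then $K$ has compact resolvent.
\end{proposition}

\begin{proof}
We must show that $\mathscr B$ is precompact in $L^2(m)$. The fields $\pv$ and $[\pv,T]$ span the plane. By H\"ormander's subelliptic estimate \cite{Ho}, $\mathscr B$ is bounded in $H^s_{\rm loc}$ for some $s>0$, hence precompact in $L^2_{\rm loc}$. Large velocities are controlled by $\|vf\|\le3$. Small ones are controlled by the Sobolev inequality in $v$, which gives $\int_{|v|\le\varepsilon}|f|^2dm\lesssim\varepsilon$ for $\varepsilon\le1$. By symmetry, it remains to prove that
$$\Theta(R):=\int_{\Omega\cap\{x>R\}}q\,d\sigma=\sqrt{2\pi}\int_{x>R}|v|\,|f|^2dm$$
tends to zero as $R\to\infty$, uniformly on $\mathscr B$.

Let $A_E=\{x>R:V(x)<E-\delta\}$. By Lemma \ref{qlemma},
\begin{equation}\label{Theta}
\Theta(R)\lesssim\delta+\int e^{-E}dE\int_{A_E}q_\delta(x,E)\,dx .
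\end{equation}
Given $\eta\in(0,1)$, choose $R_0$ such that $e^{V(x)}\mu(x,\infty)\le\eta$ for $x\ge R_0$, and every well in $[R_0,\infty)$ has mean depth at most $\eta$. Take $R\ge R_0+2$. Let $I=(y,z)$ be a well of level $E$ which meets $A_E$. There are two cases.

(a) Let $y\ge R_0$. Then $|I|\le e^{V(y)}\mu(y,\infty)\le\eta$. Chebyshev's inequality gives $|A_E\cap I|\le\eta|I|/\delta$. Since $\sup_Iq_\delta\le|I|^{-1}\int_Iq_\delta+\int_I|\partial_xq_\delta|$, we obtain
$$\int_{A_E\cap I}q_\delta\,dx\le\frac\eta\delta\int_Iq_\delta\,dx+\eta\int_I|\partial_xq_\delta|\,dx .$$

(b) Let $y<R_0$. Put $w=\sqrt\eta$ and $\Lambda=\log(1/w)$. For $R_0\le x\le z-w$ we have
$$we^{-E}\le\mu(x,\infty)\le\eta e^{-V(x)},$$
that is, $E-V(x)\ge\Lambda$. Also $z-2w\ge R_0$. Comparing $(z-w,z)$ with its translate $(z-2w,z-w)$, we get
\begin{align*}
\int_{A_E\cap I}q_\delta\,dx&\le2\int_{R_0}^{z-w}q_\delta\,dx+w\int_I|\partial_xq_\delta|\,dx\\
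&\le\frac2{\sqrt\Lambda}\int_I\sqrt{E-V}\,q_\delta\,dx+\sqrt\eta\int_I|\partial_xq_\delta|\,dx .
\end{align*}

Sum over the wells, insert the result in (\ref{Theta}), and use Lemma \ref{qlemma}. This gives
$$\Theta(R)\lesssim\delta+\eta/\delta+\Lambda^{-1/2}+C_\delta\sqrt\eta.$$
The right-hand side is made small by choosing first $\delta$ and then $\eta$.
\end{proof}

\begin{theorem}\label{main2}
Let $V\in C^\infty(\R)$, $\int e^{-V}dx<\infty$ and $\gamma>0$. Then $K$ has compact resolvent iff (\ref{C1}) and (\ref{C2}) hold.
\end{theorem}

\begin{proof}
After the substitution $y=\gamma x$, this is Propositions \ref{nec} and \ref{suf}.
\end{proof}

Sufficient conditions for compactness, in every dimension, are given in \cite{HeN,HN,Li} in terms of derivatives of $V$, and in \cite{BNV,Be} for classes of polynomials. Theorem \ref{main2} involves no derivative.

\section{The Helffer--Nier conjecture and the Poincar\'e inequality}

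We now compare $K$ with its reversible counterpart, first for compactness and then for exponential convergence.

\subsection*{The Helffer--Nier conjecture}

For $V\in C^\infty(\R^d)$, with $e^{-V}$ integrable or not, Helffer and Nier consider
$$v\cdot\nabla_x-\nabla V\cdot\nabla_v-\Delta_v+\frac{|v|^2}4-\frac d2\qquad\text{and}\qquad
W=-\Delta+\frac{|\nabla V|^2}4-\frac{\Delta V}2$$
on the unweighted $L^2$ spaces. Conjugation by $e^{-H/2}$ takes the first operator to the $d$-dimensional version of $K$, with $\gamma=1$. Conjugation by $e^{-V/2}$ takes the Witten Laplacian $W$ to the operator of the form $\int|\nabla\psi|^2d\mu$ on $L^2(\mu)$. They proved that $W$ has compact resolvent whenever $K$ has \cite[Theorem 1.1]{HN}. Their conjecture is the converse. The papers cited after Theorem \ref{main2} contain the partial results known to us, and we know of no earlier counterexample.

When $d=1$ and $\mu$ is finite, the Kac--Krein criterion \cite{KK,C05} says that $W$ has compact resolvent iff
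\begin{equation}\label{KK}
\mu(x,\infty)\int_0^xe^V\to0\quad(x\to\infty),\qquad\mu(-\infty,x)\int_x^0e^V\to0\quad(x\to-\infty).
\end{equation}
This condition is insensitive to bounded perturbations of $V$, while (\ref{C2}) is not.

\begin{theorem}
{\rm(1)} For $V(x)=x^2+\sin(x^3)$ on $\R$, the resolvent of $W$ is compact and that of $K$ is not.

{\rm(2)} The same is true for the polynomial $V(x_1,x_2)=x_1^2x_2^2-x_1^3x_2^3$ on $\R^2$.

{\rm(3)} The conjecture does hold on $\R$ if $\mu$ is finite and $V$ has finitely many critical points.
\end{theorem}

\begin{proof}
(1) Condition (\ref{KK}) holds for $x^2$, hence for $V$. Let $z_n^3=(2n-\frac12)\pi$. Then
$$V\big(z_n+y/(3z_n^2)\big)-z_n^2\longrightarrow-\cos y$$
locally uniformly in $y$. So the mean depth of the well of level $z_n^2$ around $z_n$ tends to $2/\pi$. Thus (\ref{C2}) fails, and Theorem \ref{main2} applies.

(2) Write $V=P(x_1x_2)$ with $P(s)=s^2-s^3$. The product $\int_{-\infty}^se^{-P}\int_s^\infty e^P$ is continuous and tends to $0$ as $s\to\pm\infty$. By Hardy's inequality \cite{Mu}, there is $\lambda>0$ such that
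$$\int|\psi'|^2e^{-P}ds\ge\lambda\int|\psi|^2e^{-P}ds,\qquad\psi\in C_c^\infty(\R).$$
Apply this in each variable, with the other one fixed. After scaling we get
$$\int|\nabla\psi|^2d\mu\ge\lambda\int(x_1^2+x_2^2)|\psi|^2d\mu,\qquad\psi\in C_c^\infty(\R^2).$$
By Rellich's theorem, $W$ has compact resolvent.

Choose $\theta\in C_c^\infty(-\frac1{10},\frac1{10})$ with $\theta=1$ near $0$. For $n\ge2$, put
$$f_n=1_{\{|x_1x_2|<1/2\}}\,\theta(Y)\,\theta(x_1-n)\,\theta(v_1),\qquad Y=\frac{v_2^2}2+P(x_1x_2).$$
Since $P(s)\ge s^2/2$ for $|s|\le1/2$, these functions belong to $C_c^\infty$. Their supports are disjoint. On them, $v$, $x_2$ and $x_1x_2$ are bounded uniformly in $n$. So are
$$TY=v_1x_2P'(x_1x_2),\qquad Tx_1=v_1,\qquad Tv_1=-x_2P'(x_1x_2).$$
Therefore $\sup_n\sup|Kf_n|<\infty$. The support of $f_n$ has $m$-measure $\lesssim1/n$, and $f_n=1$ on a set of measure $\gtrsim1/n$. Hence $f_n/\|f_n\|$ is an orthonormal sequence, bounded in the graph norm of $K$. The resolvent of $K$ is not compact.

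(3) Assume (\ref{KK}). Every well contains a critical point, so (\ref{C2}) is void. For large $x$ the potential is increasing. If $e^{V(x)}\mu(x,\infty)\ge\varepsilon$ at such a point, put $y=x+\varepsilon/2$. Then
$$\mu(y,\infty)\ge\frac\varepsilon2e^{-V(x)},\qquad\int_x^ye^V\ge\frac\varepsilon2e^{V(x)}.$$
By (\ref{KK}), this cannot happen for arbitrarily large $x$. The left tail is symmetric. So (\ref{C1}) holds, and Theorem \ref{main2} applies.
\end{proof}

Adding $x_2^2+\dots+x_d^2$ to the potential in (1) gives a counterexample with finite Gibbs measure in every dimension. Indeed $W$ is then a tensor sum of operators with compact resolvent, while $K$ acts on functions of $(x_1,v_1)$ as before.

\subsection*{The Poincar\'e inequality}

By Corollary \ref{three}, exponential convergence of the Kramers equation implies the Poincar\'e inequality for $\mu$. The converse fails even when $W$ has discrete spectrum. So the restrictions on the derivatives of $V$ in the theory of hypocoercivity cannot simply be dropped.

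\begin{example}
Let $\theta\in C_c^\infty(-1,1)$ satisfy $0\le\theta\le1=\theta(0)$, and put
$$V(x)=x^2+\sum_{k\ge1}k^2\,\theta\big(e^{2k^2}(x-k)\big).$$
Then $W$ has compact resolvent, and so $\mu$ satisfies the Poincar\'e inequality. However, $\tau_\gamma=\infty$ for every $\gamma>0$.
\end{example}

\begin{proof}
On the support of the $k$th term we have $V\le2k^2+1$, so this support contributes at most $2e$ to $\int e^V$. Thus $\int_0^xe^V\le\int_0^xe^{y^2}dy+2e(x+1)$ for $x>0$. Since $V\ge x^2$, condition (\ref{KK}) follows.

Let $J_i$ be a cell containing the integer $k\ge1$. Then $M_i\ge2k^2$ and $|b_i-k|\le1/\gamma$. Also $V(x)=x^2$ on at least half of every unit interval. For large $k$, therefore,
$$B_\gamma\ge\rho(b_i,b_i)\,e^{M_i}\gtrsim\exp\big[2k^2-(k+1+1/\gamma)^2\big].$$
Hence $B_\gamma=\infty$, and Theorem \ref{main1} applies.
\end{proof}

Two questions remain open. The proofs of Theorems \ref{main1} and \ref{main2} use the fact that on the line the energy determines the orbit within a well, and we have no corresponding criteria for $d\ge2$. Also, our polynomial counterexample has infinite Gibbs measure. We do not know whether the Helffer--Nier conjecture holds for polynomials on $\R^d$, $d\ge2$, with $e^{-V}$ integrable.

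\end{document}
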